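\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\off}{\text{ off }}
\newcommand{\ins}{\text{ in }}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\sd}{\mathsf{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defin}{Definition}
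\newtheorem{remk}{Remark}

\title[The one-arm scaling function in high dimensions]{The Subcritical Scaling Function of the One-Arm Probability in High Dimensional Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the first-order asymptotics of the one-arm probability $\pi_p(n)$ of high dimensional percolation as $p\nearrow p_c$, uniformly over all $n\ge1$. For $d$ sufficiently large, the result reads $\pi_p(n)/\pi_{p_c}(n)=(1+o(1))f(n/\xi(p))$. Here $\xi$ is the correlation length, and $f(s)$ is obtained from the solution of $\Delta U=s^2U+U^2$ which blows up on the boundary of a cube. For connections to a hyperplane, the scaling function is $(s/2)^2/\sinh^2(s/2)$. A version of the result holds whenever $d>6$ and the critical two-point function is comparable to the Green's function.

We also prove that $\pi_p(n)\asymp(n^{-2}+p_c-p)e^{-n/\xi(p)}$ for all $n$ and all $p\le p_c$. This closes the exponential gap between the upper and lower bounds of Chatterjee--Hanson--Sosoe and Hutchcroft--Michta--Slade.
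\end{abstract}

\maketitle

\section{Introduction}

Scaling theory predicts that slightly subcritical percolation differs from critical percolation through a single length, the correlation length $\xi(p)$. Let $\pi_p(n)$ be the probability that the origin is connected to distance $n$. The prediction is that $\pi_p(n)/\pi_{p_c}(n)$ is asymptotically a function of $n/\xi(p)$; see \cite[Chapter 9]{G99}. In high dimensions, Chatterjee, Hanson and Sosoe \cite[Theorem 1]{CHS}, and independently Hutchcroft, Michta and Slade \cite[Theorem 1.2]{HMS}, proved a coarse form of this statement: for $p\in[p_c/2,p_c]$ and $n\ge1$,
\begin{equation}\label{eq:chs}
c\,n^{-2}e^{-Cn\sqrt{p_c-p}}\le\pi_p(n)\le C\,n^{-2}e^{-cn\sqrt{p_c-p}} .
\end{equation}
The two sides of \eqref{eq:chs} differ by a factor exponentially large in $n/\xi(p)$.

This paper proves the prediction in its exact form. We obtain (a) the existence of the scaling function, and a formula for it; (b) convergence with a \emph{relative} error tending to zero uniformly in $n$, including distances arbitrarily far beyond the correlation length; and (c) upper and lower bounds on $\pi_p(n)$ which agree up to a constant factor in the entire subcritical phase.

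\subsection{The model and the main results}

We consider Bernoulli bond percolation on the nearest-neighbor lattice $\Zd$, with law $\prob_p$ and critical probability $p_c$. The open cluster of $x$ is $\fC(x)$, and $x\lra T$ means that $\fC(x)$ meets $T$. We write $|x|$ for the Euclidean norm and $\|x\|$ for the $\ell^\infty$ norm, and set $\br x=1+|x|$. Let
\[B(n)=\{x\in\Zd:\|x\|\le n\},\qquad H_n=\{x\in\Zd:x_1\ge n\},\]
and let $\partial A$ be the set of vertices of $A$ having a neighbor outside $A$. The two-point function is $\tau_p(x)=\prob_p(0\lra x)$. The symbol $\asymp$ means that the ratio of the two sides is bounded between positive constants. Our hypothesis is the one used in \cite{CHS}.

\begin{defin}\label{def:hd}
We are in \emph{high dimensions} if $d>6$ and $\tau_{p_c}(x)\asymp\br x^{2-d}$.
\end{defin}

This holds for every $d\ge11$ \cite{H08,FH17}.

\begin{defin}
The \emph{one-arm} and \emph{point-to-hyperplane} probabilities are
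\[\pi_p(n)=\prob_p(0\lra\partial B(n)),\qquad h_p(n)=\prob_p(0\lra H_n).\]
For $p<p_c$, the \emph{correlation length} $\xi(p)$ and the \emph{mass} $m(p)$ are given by
\[m(p)=\frac1{\xi(p)}=-\lim_{n\to\infty}\frac{\log\pi_p(n)}n=-\lim_{n\to\infty}\frac{\log\tau_p(n\ve_1)}n\]
(see \cite[Section 6.2]{G99}). We put $\xi(p_c)=\infty$.
\end{defin}

The scaling functions are as follows.

\begin{defin}\label{def:f}
Let $Q=(-1,1)^d$. For $s\ge0$, let $U_s$ be the positive solution of
\begin{equation}\label{eq:pde}
\Delta U=s^2U+U^2\ \text{ in }Q,\qquad U(x)\to\infty\ \text{ as }x\to\partial Q .
\end{equation}
It exists and is unique by Lemma \ref{lem:pde}. We set
\[f(s)=\frac{U_s(0)}{U_0(0)},\qquad f_H(s)=\left(\frac{s/2}{\sinh(s/2)}\right)^2,\qquad f_H(0)=1 .\]
\end{defin}

\begin{thm}\label{thm:main}
In high dimensions, let $k=k(n,p)=\min\{n,\lceil\xi(p)\rceil\}$. As $p\nearrow p_c$,
\begin{align}
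n^2\pi_p(n)&=(1+o(1))\;k^2\pi_{p_c}(k)\;f\big(n/\xi(p)\big),\label{eq:main1}\\
n^2h_p(n)&=(1+o(1))\;k^2h_{p_c}(k)\;f_H\big(n/\xi(p)\big),\label{eq:main2}
\end{align}
where the $o(1)$ terms are uniform over all $n\ge1$. The function $f$ is continuous and nonincreasing, and
\begin{equation}\label{eq:ftail}
f(s)\sim\frac{12d}{U_0(0)}\,s^2e^{-s}\qquad\text{as }s\to\infty .
\end{equation}
\end{thm}

The proof also shows that $k^2\pi_{p_c}(k)$ is slowly varying, and that $h_{p_c}(k)/\pi_{p_c}(k)\to6/U_0(0)$. Blanc-Renaudie and Hutchcroft \cite{BH} proved that $k^2\pi_{p_c}(k)$ has a positive limit when $d$ is sufficiently large; see also \cite{CCFK}. In that case the auxiliary length $k$ disappears.

\begin{cor}\label{cor:main}
In high dimensions, suppose that $k^2\pi_{p_c}(k)$ converges, as it does for all sufficiently large $d$. Then
\[\lim_{p\nearrow p_c}\ \sup_{n\ge1}\left|\frac{\pi_p(n)}{\pi_{p_c}(n)\,f(n/\xi(p))}-1\right|=0,\]
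and the same is true with $h$ and $f_H$ in place of $\pi$ and $f$.
\end{cor}

Our second theorem does not require $p$ to be near $p_c$.

\begin{thm}\label{thm:const}
In high dimensions, there is a $C=C(d)$ such that for all $p\in(0,p_c]$ and $n\ge1$,
\[\frac1C\,\big(n^{-2}+p_c-p\big)\,e^{-n/\xi(p)}\le\pi_p(n)\le C\,\big(n^{-2}+p_c-p\big)\,e^{-n/\xi(p)} .\]
\end{thm}

Thus, once the true exponential rate is used, the factor $n^{-2}$ in \eqref{eq:chs} is correct only up to the correlation length. Beyond that length the prefactor stays of order $p_c-p$.

\begin{remk}
Theorems \ref{thm:main} and \ref{thm:const} assume nothing beyond Definition \ref{def:hd}. We use \cite{BH} only to verify the hypothesis of Corollary \ref{cor:main}. We do not prove that hypothesis from Definition \ref{def:hd}, we obtain no rate of convergence, and we do not treat $p>p_c$.
\end{remk}

\subsection{Earlier work related to our results}

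For each fixed $p<p_c$ and every $d\ge2$, Ornstein--Zernike theory gives sharp asymptotics for long connections \cite{CCC,CI}. Those results are not uniform as $p\nearrow p_c$.

\subsubsection{Two dimensions}
Kesten's scaling relations \cite{K87} yield a planar analogue of \eqref{eq:chs}. On the triangular lattice, the near-critical scaling limit was constructed by Garban, Pete and Schramm \cite{GPS}. D'Alimonte and Manolescu \cite{DM} recently developed a planar Ornstein--Zernike theory which is uniform near $p_c$ up to constants. Theorem \ref{thm:const} is in the same spirit.

\subsubsection{High dimensions}
Hara \cite{H90} showed that $\xi(p)\asymp(p_c-p)^{-1/2}$, and Kozma and Nachmias \cite{KN11} that $\pi_{p_c}(n)\asymp n^{-2}$. The bounds \eqref{eq:chs} interpolate between these results. Shorter routes to one-arm estimates have since been found in \cite{EGPS,PS}.

Two recent developments are closest to our work. At $p_c$, the papers \cite{BH,CCFK} prove convergence of large clusters to super-Brownian motion and deduce first-order asymptotics for $\pi_{p_c}(n)$. For bounded $n/\xi(p)$, our formulas are what one would predict by randomly pruning that limit, but a scaling limit does not control the regime $n/\xi(p)\to\infty$. Below $p_c$, Liu and Slade \cite{LS} used the lace expansion to describe the crossover of the \emph{two-point function} from critical to Ornstein--Zernike decay for $d\ge15$. Our intermediate two-point estimates \eqref{eq:095} and \eqref{eq:S} overlap with their results in those dimensions; here we derive them from Definition \ref{def:hd}. The two-point function satisfies a linear equation, whereas the one-arm probability satisfies a nonlinear one.

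\subsubsection{Sources of the method}
We explore the cluster of the origin at a parameter $q<p$ and then sprinkle its boundary. Comparisons between two parameters with triangle-type errors go back to Aizenman and Newman \cite{AN84}. An effective random walk built from subcritical connections is central in \cite{DMPS}, and slightly subcritical clusters serve as building blocks in \cite{BN}.

The input which makes our comparison asymptotically exact is the construction of the incipient infinite cluster (IIC) by Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS}. Asselah, Schapira and Sousi \cite{ASS} used the IIC in a related way to define a percolation capacity. The connection between \eqref{eq:pde} and hitting probabilities of branching systems is classical \cite{D91,LG99}. We pass to the limit in the manner of Barles and Souganidis \cite{BS}.

\subsection{Organization, constants, and a standing assumption}

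Section \ref{sec:prelim} lists the results we quote. Section \ref{sec:sprinkle} derives approximate equations for connection probabilities, and Section \ref{sec:mass} expresses $\xi(p)$ through their coefficients. In Section \ref{sec:window}, a maximum principle settles the case of bounded $n/\xi(p)$. The lattice-dependent coefficients need not be shown to converge, because they cancel in ratios.

Iterating the equations would accumulate an error over each correlation length. Section \ref{sec:far} avoids this by lowering the parameter only in a half-space near the target, so that an arbitrary distance is covered in one step. The theorems are proved in Section \ref{sec:proofs}.

From now on we assume high dimensions. The letters $c,C$ denote positive constants, possibly different at each appearance, which depend only on $d$ unless we say otherwise.

\section{Further notation and preliminaries}\label{sec:prelim}

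We write $B(x;r)=x+B(r)$, and $\dist$ denotes $\ell^\infty$ distance. A connection is \emph{in} $A$ if all vertices of its path lie in $A$, and \emph{off} $A$ if none does. All half-spaces have normal vector $\pm\ve_i$ for some $i$. By symmetry, $h_p(n)\le\pi_p(n)\le2d\,h_p(n)$. We put
\[\ell_p=(p_c-p)^{-1/2},\qquad\chi(p)=\sum_x\tau_p(x),\qquad S(j)=S_p(j)=\sum_{x\in H_j}\tau_p(x).\]
For $F\ge0$ on $\Zd$ and $\mu\in\R^d$, let $\hat F(\mu)=\sum_xF(x)e^{\mu\cdot x}$. For real $\mu$, $\hat F(\mu)$ stands for $\hat F(\mu\ve_1)$. For a measure $\cM$ on $\Zd$, $|\cM|$ is its total mass and $\cM(F)$ is the integral of $F$.

\subsection*{Correlation inequalities}
We use the FKG and BK inequalities \cite[Chapter 2]{G99}, also for inhomogeneous product measures. If $x$ is connected to both $A$ and $A'$, then $\{x\lra w\}\circ\{w\lra A\}\circ\{w\lra A'\}$ occurs for some $w$. We call the resulting BK estimate the \emph{tree bound}. The inequalities of this type in \cite{AN84} give
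\begin{equation}\label{eq:moments}
\E_p|\fC(0)|^2\le\chi(p)^3,\qquad\E_p|\fC(0)|^3\le3\chi(p)^5 .
\end{equation}
The second moment method for $|\fC(0)\cap H_n|$ and the tree bound give, for $p<p_c$,
\begin{equation}\label{eq:second}
h_p(n)\ge\frac{S(n)^2}{\sum_w\tau_p(w)S(n-w_1)^2}.
\end{equation}
The next lemma is a variant of Newman's covariance inequality \cite{N80}.

\begin{lem}\label{lem:poisson}
Let $A_1,\dots,A_k$ be increasing events under a product measure, and $Z=\sum_i\prob(A_i)$. Then
\[\Big|\prob\Big(\bigcup_iA_i\Big)-(1-e^{-Z})\Big|\le\sum_i\prob(A_i)^2+\sum_{i<j}\Cov(\one_{A_i},\one_{A_j}).\]
\end{lem}

\begin{proof}
Let $I_j$ be the indicator of $\bigcup_{i<j}A_i$. Both $I_j$ and $\sum_{i<j}\one_{A_i}-I_j$ are increasing. By FKG, the quantity
\[\prob\Big(\bigcap_{i\le j}A_i^c\Big)-\prob\Big(\bigcap_{i<j}A_i^c\Big)\prob(A_j^c)=\Cov(I_j,\one_{A_j})\]
lies between $0$ and $\sum_{i<j}\Cov(\one_{A_i},\one_{A_j})$. Now induct on $j$, and use $|\prod(1-a_i)-\prod e^{-a_i}|\le\sum a_i^2$ for $a_i\in[0,1]$.
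\end{proof}

\subsection*{Subcritical estimates}
For every $p\in(0,p_c)$, with $m=m(p)$,
\begin{equation}\label{eq:basic}
\tau_p(x)\le e^{-m\|x\|},\qquad\sum_{x:\,x_1=j}\tau_p(x)\ge e^{-mj}\quad(j\ge0).
\end{equation}
The first bound is in \cite[Section 6.2]{G99}. For the second, note that the sum is submultiplicative in $j$ by BK, and is at least $\tau_p(j\ve_1)$. It follows that $\hat\tau_p(\mu)<\infty$ for $0\le\mu<m$, and that $\hat\tau_p(\mu)\to\infty$ as $\mu\nearrow m$.

For $p\in[p_c/2,p_c)$ we use \eqref{eq:chs}, its consequence $\xi(p)\asymp\ell_p$, and
\begin{gather}
\chi(p)\asymp\ell_p^2,\qquad\prob_p(|\fC(0)|>t)\le Ct^{-1/2},\label{eq:volume}\\
\tau_p(x)\le C\br x^{2-d}e^{-c|x|/\ell_p}.\label{eq:hms}
\end{gather}
Here \eqref{eq:volume} is from \cite{AN84,BA91}, and \eqref{eq:hms} is \cite[Theorem 1.1]{HMS}.

\subsection*{Half-space estimates}
Let $\mathbb H$ be a half-space and $x,y\in\mathbb H$. By \cite[Theorem 6]{CHS},
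\begin{equation}\label{eq:hs}
\prob_{p_c}(x\lra y\ins\mathbb H)\le C\big(1+\dist(y,\partial\mathbb H)\big)\br{x-y}^{1-d}.
\end{equation}
When $y\in\partial\mathbb H$ and $p\in[p_c/2,p_c)$, this improves to
\begin{equation}\label{eq:hsexp}
\prob_p(x\lra y\ins\mathbb H)\le C\br{x-y}^{1-d}e^{-c|x-y|/\ell_p}.
\end{equation}
Indeed, \cite[Section 5.1]{CHS} provides an integer $L\asymp\ell_p$ with $\sum_{z\in\partial B(kL)}\prob_p(0\lra z\ins B(kL))\le e^{-k}$ for all $k\ge4$. If $k=\lfloor\|x-y\|/2L\rfloor\ge4$, cut the path at its first visit to $\partial B(x;kL)$ and apply BK and \eqref{eq:hs}. Otherwise \eqref{eq:hs} already suffices.

\subsection*{The incipient infinite cluster}
We use \cite[Theorem 1.1]{CCHS}, which holds under Definition \ref{def:hd}. There is a probability measure $\nu$ such that, for each event $E$ depending on finitely many edges,
\begin{equation}\label{eq:iic}
\lim_{R\to\infty}\ \sup_{V,D}\big|\prob_{p_c}(E\mid0\lra V\off D)-\nu(E)\big|=0 .
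\end{equation}
The supremum is over $V,D\subseteq\Zd\setminus B(R)$ such that some lattice path off $D$ joins $0$ to $V$. (The statement in \cite{CCHS} is for arbitrary sequences $(V_R,D_R)$, which is equivalent.) Taking $V=\partial B(R+1)$ and $D=\varnothing$ shows that $\nu$ is invariant under the lattice symmetries fixing $0$.

\subsection*{The limiting equation}
The following facts are classical (compare \cite{D91,LG99}), and we recall their proof.

\begin{lem}\label{lem:pde}
Problem \eqref{eq:pde} has a unique positive solution $U_s\in C^\infty(Q)$. If $s\le s'$, then $0\le U_s-U_{s'}\le(s'^2-s^2)/2$.
\end{lem}

\begin{proof}
By the method of sub- and supersolutions, the equation has a solution with boundary value $j$ and values in $[0,j]$. By the maximum principle, these solutions increase with $j$ and lie below the supersolution $6\sum_i[(1-x_i)^{-2}+(1+x_i)^{-2}]$. Their limit solves \eqref{eq:pde}. It is smooth by interior estimates and positive by the strong maximum principle.

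Let $U,U'$ be solutions with arbitrary parameters $s,s'$. For $\lambda>1$, the function $\Phi(x)=\lambda^2U(\lambda x)$ satisfies $\Delta\Phi=\lambda^2s^2\Phi+\Phi^2$ in $Q/\lambda$. Suppose the maximum $t$ of $U'-\Phi$ over $Q/\lambda$ is positive. At a maximizer,
\[s'^2(\Phi+t)+(\Phi+t)^2\le\lambda^2s^2\Phi+\Phi^2,\]
so $2t\le\lambda^2s^2-s'^2$. Letting $\lambda\searrow1$ gives $U'\le U+(s^2-s'^2)_+/2$, which implies the remaining claims.
\end{proof}

In the domain $\{x\in\R^d:x_1<1\}$, the same equation has the explicit solution
\begin{equation}\label{eq:W}
W_s(x)=\frac{3s^2}{2\sinh^2\big(s(1-x_1)/2\big)},\qquad W_0(x)=\frac6{(1-x_1)^2}.
\end{equation}
It blows up on the boundary, and $W_s(0)=6f_H(s)$.

\section{Sprinkling the boundary of a subcritical cluster}\label{sec:sprinkle}

\subsection{Escape probabilities}
For finite $A\subseteq\Zd$, define the decreasing limit
\[g(A)=\lim_{j\to\infty}\nu(0\lra\partial B(j)\off A).\]
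The next lemma shows that avoiding $A$ multiplies the probability of a long connection by about $g(A)$. It is essential that the target may lie far beyond the correlation length.

\begin{lem}\label{lem:escape}
For each finite $A$ and $\eta>0$, there are $R<\infty$ and $q<p_c$ such that, for all $p\in[q,p_c]$ and $T\subseteq\Zd\setminus B(R)$,
\[\big|\prob_p(0\lra T\off A)-g(A)\prob_p(0\lra T)\big|\le\eta\,\prob_p(0\lra T).\]
\end{lem}

\begin{proof}
By monotone convergence we may take $T$ finite and nonempty. We take $p\ge p_c/2$.

\emph{Step 1.} Let $E$ depend on finitely many edges. We show that $|\prob_p(E\mid0\lra T)-\nu(E)|\le\eta/3$ if $T$ is far enough from $0$ and $p$ is close enough to $p_c$.

Choose $R$ such that $E$ depends only on edges in $B(R)$ and the supremum in \eqref{eq:iic} is at most $\eta/6$. Suppose $T\cap B(R+1)=\varnothing$. Let $D$ be the almost surely finite set of vertices connected to $T$ off $B(R+1)$. Let $V\subseteq\partial B(R+1)$ be the set of vertices outside $D$ joined to $D$ by an open edge. The value of $(V,D)$ is determined by the edges touching $D$, and $0\lra T$ if and only if $0\lra V$ off $D$. Hence $\prob_p(E\mid0\lra T)$ is a weighted average of the numbers $\prob_p(E\mid0\lra V\off D)$, over deterministic pairs $(V,D)$ of this form with $V\ne\varnothing$.

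Each of these conditioning events has probability at least $(p_c/2)^{d(R+1)}$. For $R'>R+1$, it differs from $\{0\lra V\ins B(R')\setminus D\}$ by an event of probability at most $\pi_{p_c}(R')$. For fixed $R'$ there are only finitely many truncated events, each depending on finitely many edges. So, as $p\nearrow p_c$, the numbers being averaged converge to their critical values uniformly in $(V,D)$. This proves the claim.

\emph{Step 2.} Let $E_j=\{0\lra\partial B(j)\off A\}$, where $A\subseteq B(j)$ and $T\cap B(j)=\varnothing$. Then $\{0\lra T\off A\}\subseteq E_j\cap\{0\lra T\}$. On the difference of these two events, follow an open path from $0$ to $T$, starting from its last visit to $A$. This segment avoids the cluster of $0$ off $A$. By BK and FKG, the difference therefore has probability at most
\[\pi_p(j)\sum_{x\in A}\prob_p(x\lra T)\le C(A)\,j^{-2}\,\prob_p(0\lra T).\]
Choose $j$ so that $C(A)j^{-2}$ and $\nu(E_j)-g(A)$ are both at most $\eta/3$, and apply Step 1 to $E_j$.
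\end{proof}

For each $j\ge1$, choose an integer $R_j\ge j$ and $q_j\in[p_c/2,p_c)$ for which Lemma \ref{lem:escape} holds with $\eta=1/j$ and every $A\subseteq B(j)$. We may arrange that $q_j$ increases strictly to $p_c$ and that
\begin{equation}\label{eq:qj}
2d\,|B(R_j+1)|\,(2/p_c)^{d(R_j+1)}\,\frac{p_c-q_j}{1-p_c}\le\frac1j .
\end{equation}
For $q\in[q_j,q_{j+1})$ and $q<p\le p_c$, we always write
\[r=j,\qquad R=R_j,\qquad\ell=\ell_q,\qquad\eps=\frac{p-q}{1-q}.\]
Thus $r\to\infty$ as $q\nearrow p_c$. Also $r\le R\le C\log\ell$, $\eps\le1/r$ and $\eps\le C\ell^{-2}$.

Given a target $T$ and a set $K$, put $u(y)=\prob_p(y\lra T)$ and $u^K(y)=\prob_p(y\lra T\off K)$. If $\dist(y,T)>R$, then
\begin{equation}\label{eq:local}
-\frac{u(y)}r-\sum_{z\in K\setminus B(y;r)}\tau_p(z-y)u(z)\ \le\ u^K(y)-g\big((K-y)\cap B(r)\big)u(y)\ \le\ \frac{u(y)}r .
\end{equation}
Indeed, Lemma \ref{lem:escape} applies to $u^{K\cap B(y;r)}(y)$. By BK, this exceeds $u^K(y)$ by at most the displayed sum.

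\subsection{The exploration}\label{sec:explore}
Let $\Lambda$ be either $\Zd$ or $H_n$ with $n\ge1$. Give the edges independent uniform labels in $[0,1]$, and call an edge $p$-open if its label is at most $p$.

\begin{defin}
An edge with both endpoints in $\Lambda$ is \emph{retained} if it is $q$-open. Any other edge is retained if it is $p$-open. Let $K$ be the set of vertices joined to $0$ by retained edges. Let $\cB$ be the set of oriented edges $e=(e^-,e^+)$ with $e^-\in K\cap\Lambda$ and $e^+\in\Lambda\setminus K$. Define the random measure
\[\cM=\sum_{e\in\cB}g\big((K-e^+)\cap B(r)\big)\,\delta_{e^+}.\]
\end{defin}

Write $\rho(y)=\prob(y\in K)$ and $\rho(y,z)=\prob(y,z\in K)$. The main kernel is $a(y)=\eps\,\E\cM(\{y\})$. The error kernel is $b=b_1+b_2+b_3$, where
\begin{align*}
b_1(z)&=r^{-1}\eps\,\rho(z)\one_\Lambda(z),\\
b_2(z)&=\eps\sum_{y\in\Lambda:\,\|y-z\|>r}\rho(y,z)\,\tau_p(z-y),\\
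b_3(z)&=\eps^2\sum_{y,y'\in\Lambda}\rho(y,y')\,\tau_p(z-y)\,\tau_p(z-y').
\end{align*}
By FKG, moving an argument of $\rho$ to a neighboring vertex changes $\rho$ by a bounded factor. We use this to replace $e^-$ by $e^+$ in expectations. For instance,
\begin{equation}\label{eq:abound}
a(y)\le C\eps\,\rho(y)\one_\Lambda(y).
\end{equation}

Given $K$, the edges of $\cB$ are $p$-open with probability $\eps$, and the edges not touching $K$ are $p$-open with probability $p$, all independently. No other edge leaving $K$ is $p$-open. For a target $T$ and $e\in\cB$, let
\[A_e=\{e\text{ is $p$-open, and a $p$-open path joins $e^+$ to $T$ off $K$}\}.\]
Then $Z:=\sum_e\prob(A_e\mid K)=\eps\sum_eu^K(e^+)$. Suppose $K\cap T=\varnothing$. By considering the last exit from $K$, we see that a $p$-open path joins $0$ to $T$ exactly when some $A_e$ occurs.

We first take the target to be a point.

\begin{prop}\label{prop:linear}
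There is a constant $C_*$ such that, for $q_1\le q<p<p_c$ and $a^+=a+C_*b_1$,
\begin{equation}\label{eq:linear}
(a-C_*b)*\tau_p\le\tau_p\le2\rho+a^+*\tau_p .
\end{equation}
Consequently, whenever $\hat\tau_p(\mu)<\infty$,
\begin{equation}\label{eq:laplace}
1-\frac{2\hat\rho(\mu)}{\hat\tau_p(\mu)}-C_*\hat b(\mu)\le\hat a(\mu)\le1+C_*\hat b(\mu).
\end{equation}
\end{prop}

\begin{proof}
Let $T=\{t\}$. The events $A_e$ are empty when $t\in K$, so $\tau_p(t)=\rho(t)+\prob(\bigcup_eA_e)$. For $e\ne e'$, the tree bound gives
\[\prob(A_e\cap A_{e'}\mid K)\le\eps^2\sum_z\tau_p(z-e^+)\tau_p(z-e'^+)\tau_p(t-z).\]
By inclusion--exclusion,
\[\E Z-C(b_3*\tau_p)(t)\le\tau_p(t)-\rho(t)\le\E Z .\]

We compare $\E Z$ with $(a*\tau_p)(t)=\eps\,\E\cM(u)$. The edges with $e^+\in B(t;R)$ contribute to each of these at most
\[2d\,\eps\sum_{z\in B(t;R+1)}\rho(z)\le\rho(t),\]
by FKG and \eqref{eq:qj}. Applying \eqref{eq:local} to the other edges, we get
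\[-\rho(t)-C\big((b_1+b_2)*\tau_p\big)(t)\le\E Z-(a*\tau_p)(t)\le\rho(t)+C(b_1*\tau_p)(t).\]
This proves \eqref{eq:linear}. Multiplying by $e^{\mu\cdot t}$ and summing over $t$ gives \eqref{eq:laplace}.
\end{proof}

When the target is large, several of the $A_e$ can occur together, and the equation becomes nonlinear.

\begin{prop}\label{prop:nonlinear}
Let $q_1\le q<p\le p_c$, let $T$ be a finite union of half-spaces, and let $L>R$. Put $v(y)=u(y)\one\{\dist(y,T)\ge L\}$. Then
\begin{multline}\label{eq:nonlinear}
\big|u(0)-\E[1-e^{-\eps\cM(v)}]\big|\\ \le\prob(\dist(K,T)<3L)+C\sum_zb(z)v(z)+CL^{2-d}\eps^2\,\E|K\cap\Lambda|^2 .
\end{multline}
\end{prop}

\begin{proof}
We condition on $K$. The first term on the right pays for the case $\dist(K,T)<3L$, so assume $\dist(K,T)\ge3L$. Then $u=v$ on $K$ and at each $e^+$. By \eqref{eq:local}, the expected contribution of $|Z-\eps\cM(v)|$ is at most $C\sum_z(b_1+b_2)(z)v(z)$. It remains to bound the two errors in Lemma \ref{lem:poisson}, applied to $(A_e)_{e\in\cB}$. The first is at most $\eps^2\sum_ev(e^+)$, whose expectation is at most $C\sum_zb_1(z)v(z)$.

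For the second, let $e\ne e'$, $y=e^+$ and $y'=e'^+$. By BK, the conditional covariance of $A_e$ and $A_{e'}$ is at most $\eps^2$ times the probability that $y$ and $y'$ are both connected to $T$ off $K$, but not disjointly. On that event, take self-avoiding open paths from $y$ and $y'$ off $K$, each stopped on reaching $T$. They share an edge, so the first vertex $z$ of the second path which lies on the first is not in $T$. Moreover
\[\{y\lra z\off T\}\circ\{y'\lra z\off T\}\circ\{z\lra T\}\]
occurs. Let $j=\dist(z,T)\ge1$.

If $j\ge L$, this event has probability at most $\tau_p(z-y)\tau_p(z-y')v(z)$. These terms contribute at most $C\sum_zb_3(z)v(z)$ in expectation.

If $j<L$, apply \eqref{eq:hs} in the complement of the half-space of $T$ nearest to $z$. Since $u(z)\le Cj^{-2}$, the probability is at most $C\br{z-y}^{1-d}\br{z-y'}^{1-d}$. Such a $z$ is at distance at least $L$ from both $y$ and $y'$. By Cauchy--Schwarz, the sum over these $z$ is at most $CL^{2-d}$. As $|\cB|\le2d|K\cap\Lambda|$, this gives the last term of \eqref{eq:nonlinear}.
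\end{proof}

\subsection{Bounding the error kernel}

\begin{lem}\label{lem:loops}
\textup{(i)} If $\Lambda=\Zd$, then $\hat b(0)\le C/r$ for all $p\in(q,p_c]$.

\textup{(ii)} Suppose $\tau_p(x)\le C_0\br x^{2-d}e^{-\beta|x|}$ for all $x$. Let $0<\gamma\le1$ and $0\le\mu\le2\beta-2\gamma$. Then, for either choice of $\Lambda$,
\[\hat b(\mu)\le C(C_0)\Big(\frac1r+\frac\eps\gamma\Big)\,\eps\sum_w\rho(w)\,e^{\mu w_1-\gamma\dist(w,\Lambda)} .\]
\end{lem}

\begin{proof}
The bounds on $b_1$ are immediate. For the other two terms we use the tree bound $\rho(y,z)\le\sum_w\rho(w)\tau_p(y-w)\tau_p(z-w)$. We also use $\sum_y\br y^{2-d}\br{x-y}^{2-d}\le C\br x^{4-d}$ and, since $d\ge7$,
\begin{equation}\label{eq:sums}
\sum_{\|x\|>r}\br x^{6-2d}\le\frac Cr,\qquad\sum_x\br x^{8-2d}e^{-\gamma|x|}\le\frac C\gamma .
\end{equation}

We begin with (ii). After extracting $\rho(w)e^{\mu w_1}$, we are left with a closed polygon of two-point functions, weighted by $e^{\mu(z_1-w_1)}$. Its vertices are $w,y,z$ for $b_2$ and $w,y,z,y'$ for $b_3$. Let $P$ be its Euclidean perimeter. Any two vertices are within distance $P/2$, so the product of all exponential factors is at most $e^{-\beta P+\mu P/2}\le e^{-\gamma P}$. Since $y\in\Lambda$, we have $P\ge\dist(w,\Lambda)$ for the triangle and $P\ge\dist(w,\Lambda)+|y-y'|$ for the quadrilateral. Now apply the first sum in \eqref{eq:sums} with $x=z-y$, and the second with $x=y-y'$.

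In (i), $K$ is the $q$-open cluster, so the tree bound holds with $\tau_q$ throughout. By \eqref{eq:hms}, $(\tau_q*\tau_q)(x)\le C\br x^{4-d}e^{-c|x|/\ell}$. The same sums give $\hat b_2(0)\le C\eps\chi(q)/r\le C/r$ and $\hat b_3(0)\le C\eps^2\chi(q)\ell\le C/\ell\le C/r$.
\end{proof}

Part (ii) allows $\mu$ to be almost twice the known decay rate $\beta$. This will let us work at the exact mass.

\section{Identification of the correlation length}\label{sec:mass}

In this section and the next, $\Lambda=\Zd$ and $q$ is close to $p_c$. Then $\rho=\tau_q$, and the law of $\cM$ depends on $q$ alone.

\subsection{Moments of the boundary measure}
Take $\mu=0$ in \eqref{eq:laplace} and let $p\nearrow p_c$ with $q$ fixed. Since $\chi(p)\to\infty$, Lemma \ref{lem:loops}(i) gives
\[\frac{p_c-q}{1-q}\,\E|\cM|=1+O(1/r).\]
In particular $\E|\cM|\asymp\ell^2$. Define $\cN=\cM/\E|\cM|$ and $J(y)=\E\cN(\{y\})$. For every $p\in(q,p_c]$ we then have
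\begin{equation}\label{eq:alpha}
\eps\cM=\alpha\cN,\qquad a=\alpha J,\qquad\text{where}\quad\alpha=1-\ell^2/\ell_p^2+O(1/r).
\end{equation}
The function $J$ is a probability distribution, invariant under the lattice symmetries fixing $0$. By \eqref{eq:abound} at $p=p_c$, it satisfies $J\le C\ell^{-2}\tau_q$. Put
\[\sigma_q^2=\frac1{2\ell^2}\sum_yy_1^2J(y),\qquad\vartheta_q=\frac1{2\ell^2}\E|\cN|^2,\qquad\Gamma_q=\frac{\sigma_q^2}{\vartheta_q}.\]

\begin{lem}\label{lem:N}
We have $\sigma_q\asymp1$ and $\vartheta_q\asymp1$. Moreover,
\[\sum_y|y|^3J(y)\le C\ell^3,\qquad\E\Big[|\cN|\sum_y|y|\,\cN(\{y\})\Big]\le C\ell^3,\qquad\E|\cN|^3\le C\ell^4 .\]
\end{lem}

\begin{proof}
The measure $\cN$ is supported on neighbors of $K$, and its atoms are at most $C\ell^{-2}$. All upper bounds therefore follow from the tree bound, \eqref{eq:moments} and \eqref{eq:hms}.

Next, $J$ gives mass at most $C(t+\ell^{-1})^2$ to $B(t\ell)$. Taking $t$ small shows $\sigma_q\ge c$. Finally, \eqref{eq:volume} gives
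\[\E\min\{|\cN|,t\ell^2\}\le C\ell^{-2}\,\E\min\{|K|,t\ell^4\}\le C\sqrt t .\]
As $\E|\cN|=1$, for a small constant $t$ we have $\E[|\cN|;\,|\cN|>t\ell^2]\ge1/2$. Hence $\E|\cN|^2\ge t\ell^2/2$.
\end{proof}

\subsection{The mass}

\begin{prop}\label{prop:mass}
There is a $\delta_0\in(0,1/100]$ with the following property. Let $0<\delta_1\le\delta_0$, and let $q$ be close enough to $p_c$, depending on $\delta_1$. If $\delta:=\ell/\ell_p\in[\delta_1,\delta_0]$, then
\begin{equation}\label{eq:mass}
|\sigma_q\,\ell_p\,m(p)-1|\le\delta .
\end{equation}
Furthermore, for all $p<p_c$ close enough to $p_c$ and all $x$,
\begin{equation}\label{eq:095}
\tau_p(x)\le C\br x^{2-d}e^{-0.95\,m(p)|x|}.
\end{equation}
\end{prop}

\begin{proof}
Let $\bar m=1/(\sigma_q\ell_p)$. For $|\mu|\le2\bar m$ we have $\ell|\mu|\le C\delta$. So, if $\delta_0$ is small,
\begin{equation}\label{eq:tiltq}
\tau_q(x)e^{|\mu||x|}\le C\br x^{2-d}e^{-c|x|/\ell}.
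\end{equation}
Taylor's formula, the symmetry of $J$ and \eqref{eq:alpha} give
\begin{equation}\label{eq:taylor}
\hat a(\mu)=1+\delta^2\big(|\mu|^2/\bar m^2-1\big)+O(\delta^4+1/r).
\end{equation}
The same formula holds for $\hat a^+(\mu)$, because $\hat b_1(\mu)\le C/r$.

\emph{Step 1: upper bound on $\tau_p$.} Let $|\mu|=(1-\delta)\bar m$. For $\delta_0$ small and $r$ large, symmetry and \eqref{eq:taylor} give $\hat a^+(0)\le\hat a^+(\mu)\le1-\delta^3$. Iterating \eqref{eq:linear} and using $\tau_p\le1$ for the remainder, we find
\[\tau_p\le2\sum_{j\ge0}(a^+)^{*j}*\tau_q .\]
Thus $\hat\tau_p(\mu)<\infty$, and so $m(p)\ge(1-\delta)\bar m$.

Let $F(x)=\tau_p(x)e^{\mu\cdot x}$ and $F^*=\sup_{|x|\ge\ell}F(x)<\infty$. For $|x|\le2\ell$ we have $F(x)\le C\br x^{2-d}$. For $|x|>2\ell$, we use \eqref{eq:linear}, the bound $a^+\le C\ell^{-2}\tau_q$, and \eqref{eq:tiltq}:
\[F(x)\le C\ell^{2-d}+\hat a^+(\mu)F^*+C\ell^{-d}\sum_{|y|<\ell}F(y)\le C\ell^{2-d}+(1-\delta^3)F^* .\]
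Hence $F^*\le C\delta^{-3}\ell^{2-d}$. Choosing $\mu$ in the direction of $x$, and noting that $\delta\bar m\ell\ge c\delta_1^2$, we obtain
\begin{equation}\label{eq:point}
\tau_p(x)\le C(\delta_1)\br x^{2-d}e^{-(1-2\delta)\bar m|x|}\qquad\text{for all }x .
\end{equation}

\emph{Step 2: upper bound on $m(p)$.} By \eqref{eq:point}, Lemma \ref{lem:loops}(ii) applies with $\beta=(1-2\delta)\bar m$, $\gamma=0.4\bar m$ and $\mu=(1+\delta)\bar m$. It gives $\hat b(\mu)\le C(\delta_1)/r$. On the other hand, $\hat a(\mu)\ge1+\delta^3$ by \eqref{eq:taylor}. For $r$ large, this violates the upper bound in \eqref{eq:laplace}. Therefore $\hat\tau_p(\mu)=\infty$, and $m(p)\le(1+\delta)\bar m$. This proves \eqref{eq:mass}.

Finally, given $p$, choose $q$ so that $\delta=\delta_0$. Then \eqref{eq:095} follows from \eqref{eq:point}, since $(1-2\delta_0)/(1+\delta_0)\ge0.95$.
\end{proof}

\section{Arm probabilities on the scale of the correlation length}\label{sec:window}

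Fix $s\ge0$. We treat two geometries together:
\[\big(\Omega,\,U,\,\sd(x)\big)=\big(Q,\ U_s,\ 1-\|x\|\big)\qquad\text{or}\qquad\big(\{x_1<1\},\ W_s,\ 1-x_1\big).\]
Consider a sequence of triples $(n,p,q)$, with $p\le p_c$, such that
\begin{equation}\label{eq:seq}
n\to\infty,\qquad n/\xi(p)\to s,\qquad\ell_q/n\to\delta>0 .
\end{equation}
We take $\delta$ small, so that eventually $q<p$. In this section, constants may depend on $s$ but not on $\delta$, and $o(1)$ refers to the limit along the sequence. Let $T_n=\{x\in\Zd:x/n\notin\Omega\}$ and
\[w(x)=\Gamma_q^{-1}n^2\,\prob_p(x\lra T_n).\]
By \eqref{eq:chs}, for $x/n\in\Omega$ and $\sd=\sd(x/n)$,
\begin{equation}\label{eq:apriori}
c\,\sd^{-2}e^{-C\sd}\le w(x)\le C\,\sd^{-2}.
\end{equation}
We write $\cL F=\Delta F-s^2F-F^2$.

\subsection{Test functions}

\begin{lem}\label{lem:touch}
Fix $\eta,C_1>0$, and let $x_0\in\Zd$ satisfy $\sd(x_0/n)\ge5\eta$. Let $F\ge0$ be a function on $\R^d$ with $\|F\|_{C^3}\le C_1$ and $F(0)=w(x_0)$.
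\begin{enumerate}
\item If $F(y/n)\ge w(x_0+y)$ for all $y\in B(2\eta n)$, then $\cL F(0)\ge-C\delta-o(1)$.
\item If $F(y/n)\le w(x_0+y)$ for all $y\in B(2\eta n)$, then $\cL F(0)\le C\delta+o(1)$.
\end{enumerate}
Here $C=C(s,\eta,C_1)$, and the $o(1)$ is uniform in $x_0$ and $F$.
\end{lem}

\begin{proof}
Let $\psi(y)=\Gamma_qn^{-2}F(y/n)$. By Taylor's formula, symmetry and Lemma \ref{lem:N},
\begin{align*}
\Gamma_q^{-1}n^2\,\E\cN(\psi)&=F(0)+\sigma_q^2\delta^2\Delta F(0)+O(\delta^3)+o(1),\\
\Gamma_q^{-1}n^2\,\E[\cN(\psi)^2]/2&=\Gamma_q\vartheta_q\delta^2F(0)^2+O(\delta^3)+o(1),\\
\Gamma_q^{-1}n^2\,\E[\cN(\psi)^3]&=O(\delta^4)+o(1).
\end{align*}
We also have $\alpha=1-\sigma_q^2\delta^2s^2+O(\delta^3)+o(1)$. For $s=0$, this follows from \eqref{eq:alpha}, since $\ell/\ell_p\to0$. For $s>0$, we have $\ell/\ell_p\asymp\delta s$, and \eqref{eq:mass} gives $\ell^2/\ell_p^2=\sigma_q^2\ell^2m(p)^2(1+O(\delta))$.

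Recall that $\eps\cM=\alpha\cN$ and $\Gamma_q\vartheta_q=\sigma_q^2$. Using $|1-e^{-t}-t+t^2/2|\le t^3$ for $t\ge0$, we get
\begin{equation}\label{eq:consist}
\Gamma_q^{-1}n^2\,\E[1-e^{-\eps\cM(\psi)}]=F(0)+\sigma_q^2\delta^2\cL F(0)+O(\delta^3)+o(1).
\end{equation}

Now apply Proposition \ref{prop:nonlinear} with $T=T_n-x_0$ and $L=\eta n$. By \eqref{eq:chs}, the event $\{K\subseteq B(\eta n)\}$ fails with probability at most $Cn^{-2}e^{-c/\delta}\le Cn^{-2}\delta^3$. On this event, $\dist(K,T)\ge3L$ and $\cM$ is supported in $B(2\eta n)$. On that box, $v\le\psi$ in case (1) and $v\ge\psi$ in case (2).

Since $v\le Cn^{-2}$, the second error in \eqref{eq:nonlinear} is $o(n^{-2})$ by Lemma \ref{lem:loops}(i). The third is $O(n^{2-d}\ell^2)=o(n^{-2})$ by \eqref{eq:moments}. Thus, in case (1), $w(x_0)$ is at most the left side of \eqref{eq:consist} plus $C\delta^3+o(1)$. Cancel $w(x_0)=F(0)$ and divide by $\sigma_q^2\delta^2$. Case (2) is the same with the inequalities reversed.
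\end{proof}

\subsection{The comparison argument}

\begin{prop}\label{prop:window}
For each $\zeta>0$ there is a $\delta_*=\delta_*(s,\zeta)>0$ such that $\limsup|w(0)-U(0)|\le2\zeta$ along every sequence \eqref{eq:seq} with $\delta\le\delta_*$.
\end{prop}

\begin{proof}
Fix $\lambda>1$ with $(\lambda^2-1)s^2\le\zeta/2$ and $(\lambda^2-1)U(0)\le\zeta$. Below, constants and compact sets depend only on $s,\zeta,\lambda$. In the half-space geometry, $w$ and $U$ depend only on the first coordinate, so we look for maximizers on the first coordinate axis.

\emph{Upper bound.} Let $\Phi(x)=\lambda^2U(\lambda x)$ on $\Omega/\lambda$, and suppose that
\[t:=\sup\{w(x)-\Phi(x/n):x/n\in\Omega/\lambda\}\ge\zeta .\]
By \eqref{eq:apriori}, $w$ is bounded on this set and is small where $\sd$ is large. Also, $\Phi$ blows up on the boundary of $\Omega/\lambda$. So $t\le C$, and the supremum is attained at an $x_0$ with $x_0/n$ in a fixed compact subset of $\Omega/\lambda$.

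For a small fixed $\eta$, multiply $\Phi(x_0/n+\cdot)+t$ by a nonnegative smooth cutoff which equals $1$ on $[-2\eta,2\eta]^d$ and vanishes outside $[-3\eta,3\eta]^d$. The resulting $F$ satisfies the hypotheses of Lemma \ref{lem:touch}(1). However, with $\Phi$ evaluated at $x_0/n$,
\[\cL F(0)=\big((\lambda^2-1)s^2-2t\big)\Phi-s^2t-t^2\le-\zeta^2 .\]
This is a contradiction when $\delta$ is small and $n$ is large. So eventually $w(0)\le\Phi(0)+\zeta\le U(0)+2\zeta$.

\emph{Lower bound.} Let $\Psi(x)=\lambda^{-2}U(x/\lambda)$, which is bounded on $\Omega$, and suppose that
\[t:=\sup\{\Psi(x/n)-w(x):x/n\in\Omega\}\ge\zeta .\]
The function $\Psi$ is small where $\sd$ is large, and by \eqref{eq:apriori} $w$ is large where $\sd$ is small. So the supremum is attained at an $x_0$ with $x_0/n$ in a fixed compact subset of $\Omega$. There $w(x_0)\ge c$, again by \eqref{eq:apriori}.

For a small fixed $\eta$, the function $\Psi(x_0/n+\cdot)-t$ is therefore positive on $[-3\eta,3\eta]^d$. Cutting it off as before gives an $F$ satisfying the hypotheses of Lemma \ref{lem:touch}(2). At $x_0/n$ we have $\Psi\ge t\ge\zeta$, so
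\[\cL F(0)=-(1-\lambda^{-2})s^2\Psi+s^2t+t(2\Psi-t)\ge(t-\zeta/2)\Psi\ge\zeta^2/2 .\]
This is again a contradiction. So eventually $w(0)\ge\Psi(0)-\zeta\ge U(0)-2\zeta$.
\end{proof}

Since $\Gamma_q$ depends neither on $p$ nor on the target, it can now be eliminated. Define
\[\cA(k)=k^2\pi_{p_c}(k)/U_0(0).\]

\begin{cor}\label{cor:window}
Suppose that $n\to\infty$, $p\le p_c$, $n/\xi(p)\to s\in[0,\infty)$, and $k/n$ has a limit in $(0,\infty)$. Then
\[\frac{n^2\pi_p(n)}{\cA(k)}\to U_s(0),\qquad\frac{n^2h_p(n)}{\cA(k)}\to W_s(0).\]
\end{cor}

\begin{proof}
Given $\zeta$, define $q$ by $\ell_q=\delta n$ with $\delta$ small. Apply Proposition \ref{prop:window} to $(n,p,q)$ in both geometries, and to $(k,p_c,q)$ in the cube with $s=0$. The factor $\Gamma_q$ cancels in the ratios. Then let $\zeta\searrow0$.
\end{proof}

\section{Arm probabilities beyond the correlation length}\label{sec:far}

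Here $p<p_c$ is close to $p_c$, and we abbreviate $\xi=\xi(p)$ and $m=m(p)$. We use the exploration of Section \ref{sec:explore} with
\[\Lambda=H_n,\qquad\ell=\ell_q=\delta\xi,\qquad\text{so that}\qquad\eps\le C\delta^{-2}\xi^{-2}.\]
Let $\kappa=c_1/\ell$, where the constant $c_1$ is so small that
\begin{equation}\label{eq:kappa}
\hat\tau_q(\kappa)\le C\ell^2,\qquad h_q(j)\le Cj^{-2}e^{-\kappa j}\quad(j\ge1).
\end{equation}
This is possible by \eqref{eq:hms} and \eqref{eq:chs}. We always take $\delta$ small enough that $q<p$ and $\kappa\ge4m$. Constants do not depend on $\delta$, except where we have fixed its value in terms of $d$. The symbol $o(1)$ refers to $p\nearrow p_c$ with $\delta$ fixed, and is \emph{uniform in $n\ge1$}.

\subsection{A sharp bound on the expected volume}
For every set $T$,
\begin{equation}\label{eq:back}
\prob(K\cap T\ne\varnothing)\le\prob_q(0\lra T)+C\eps\sum_{z:\,z_1\le n}\tau_p(z)\,\prob_q(z\lra T).
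\end{equation}
It suffices to prove this for finite $T$. Condition on the set $D$ of vertices joined to $T$ by $q$-open paths. If $0\notin D$ and $K$ meets $T$, then a retained path from $0$ first enters $D$ through some edge $(z,z')$. This edge is retained but not $q$-open. So it is not contained in $H_n$, and $z_1\le n$. The conditional probability that it is $p$-open, and that a $p$-open path joins $0$ to $z$ off $D$, is at most $\eps\tau_p(z)$. Finally, $\prob(z'\in D)\le C\prob_q(z\lra T)$ by FKG.

\begin{lem}\label{lem:weights}
Let $M\ge1$ and $m/2\le\mu\le m$. Suppose that $S(j)\le M\xi^2e^{-\mu j}$ for all $j\in\Z$. Then, for $\mu+0.4m\le\beta\le\kappa$,
\begin{equation}\label{eq:weights}
\sum_{x:\,x_1\le n}\tau_p(x)e^{\beta(x_1-n)}+\sum_x\rho(x)e^{\beta(x_1-n)}\le CM\xi^2e^{-\mu n}.
\end{equation}
Also $\hat b(\mu)\le o(1)M$, uniformly in $M$ and $\mu$.
\end{lem}

\begin{proof}
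The hypothesis extends to real $j$, since $S(j)=S(\lceil j\rceil)$. Cutting into slabs of width $\xi$, we bound the first sum by
\[\sum_{i\ge0}S\big(n-(i+1)\xi\big)e^{-\beta i\xi}\le M\xi^2e^{-\mu n}\sum_{i\ge0}e^{1-0.4i}.\]
For the second sum with $\beta=\kappa$, apply \eqref{eq:back} to each $T=\{x\}$. This gives the bound
\[\hat\tau_q(\kappa)\big(e^{-\kappa n}+C\eps M\xi^2e^{-\mu n}\big)\le CM\xi^2e^{-\mu n},\]
since $\eps\ell^2\le C$. For smaller $\beta$, use this estimate on $\{x_1>n\}$, and use $\rho\le\tau_p$ on $\{x_1\le n\}$.

By \eqref{eq:095}, Lemma \ref{lem:loops}(ii) applies with decay rate $0.95m$ and $\gamma=0.4m$. We have $\mu w_1-\gamma\dist(w,H_n)\le\mu n+(\mu+\gamma)(w_1-n)$. So \eqref{eq:weights} gives
\[\hat b(\mu)\le C(1/r+\eps\xi)\,\eps M\xi^2=o(1)M .\qedhere\]
\end{proof}

\begin{prop}\label{prop:S}
For all $p<p_c$ close enough to $p_c$,
\begin{equation}\label{eq:S}
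S(j)\le C\xi^2e^{-mj}\qquad\text{for all }j .
\end{equation}
\end{prop}

\begin{proof}
Let $m/2\le\mu<m$. Since $\hat\tau_p(\mu)<\infty$, the quantity $\xi^{-2}S(j)e^{\mu j}$ tends to $0$ as $j\to\pm\infty$. Let $M$ be its maximum over $\Z$, attained at $N$. We show that $M\le C$ uniformly in $\mu$, which suffices.

We may assume $M\ge1$. Since $S\le\chi(p)\le C\xi^2$, we may also assume $n:=N-\lceil\xi\rceil\ge1$. Summing the upper bound in \eqref{eq:linear} over $H_N$ gives
\[M\xi^2e^{-\mu N}=S(N)\le2\sum_{x\in H_N}\rho(x)+\chi(p)\,\hat a^+(0).\]
By \eqref{eq:weights} with $\beta=\kappa$, the sum over $H_N$ is at most $CM\xi^2e^{-\mu n}e^{-c_1/\delta}$. The kernel $a^+$ is supported in $H_n$, so \eqref{eq:laplace} and Lemma \ref{lem:weights} give
\[\hat a^+(0)\le e^{-\mu n}\hat a^+(\mu)\le e^{-\mu n}(1+o(1)M).\]
Altogether, $M\le C+(Ce^{-c_1/\delta}+o(1))M$. Fix $\delta$ small and then take $p$ close to $p_c$.
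\end{proof}

We can now use Lemma \ref{lem:weights} with $\mu=m$ and $M=C$, for every small $\delta$. The next lemma says that the tilted kernel $a(y)e^{my_1}$ is nearly a probability measure on the thin slab
\[\Sigma=\{y\in\Zd:n\le y_1\le n+\sqrt\delta\,\xi\},\]
however large $n$ is.

\begin{lem}\label{lem:kernel}
We have $\hat b(m)=o(1)$, $\hat a(m)=1+o(1)$, and $\sum_{y\notin\Sigma}a(y)e^{my_1}\le C\delta$.
\end{lem}

\begin{proof}
The first claim is part of Lemma \ref{lem:weights}. By \eqref{eq:weights} and $\hat\rho(0)\le\chi(p)$, we have $\hat\rho(m)<\infty$. On the other hand, $\hat\tau_p(\mu)\to\infty$ as $\mu\nearrow m$. Taking this limit in \eqref{eq:laplace}, with $p$ and $n$ fixed, gives $|\hat a(m)-1|\le C_*\hat b(m)$. Finally, \eqref{eq:abound} and \eqref{eq:weights} with $\beta=\kappa$ give
\[\sum_{y\notin\Sigma}a(y)e^{my_1}\le C\eps\xi^2e^{-(\kappa-m)\sqrt\delta\,\xi}\le C\delta^{-2}e^{-c/\sqrt\delta}\le C\delta .\qedhere\]
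\end{proof}

\subsection{Connections to a distant hyperplane}
Define $\phi(j)=\xi^2e^{mj}h_p(j)$.

\begin{prop}\label{prop:far}
For $p<p_c$ close enough to $p_c$, we have $c\le\phi(j)\le C$ for all integers $j\ge\xi$. Moreover,
\begin{equation}\label{eq:flat}
\lim_{s\to\infty}\ \limsup_{p\nearrow p_c}\ \sup_{N>(s+1)\xi}\left|\frac{\phi(N)}{\phi(\lceil s\xi\rceil)}-1\right|=0 .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the lower bound.} For this step, fix a small $\delta$. By Lemma \ref{lem:kernel} and \eqref{eq:abound},
\[\tfrac12\le\sum_{y\in\Sigma}a(y)e^{my_1}\le C\eps\,e^{mn}S(n).\]
So $S(n)\ge c\,\xi^2e^{-mn}$ for all $n\ge1$. By \eqref{eq:S}, \eqref{eq:weights} and $S\le C\xi^2$, the denominator in \eqref{eq:second} is at most
\[C\xi^4\Big(S(n)+\sum_{w:\,w_1\le n}\tau_p(w)e^{2m(w_1-n)}\Big)\le C\xi^6e^{-mn}.\]
Hence $\phi(n)\ge c$.

\emph{Step 2: the equation.} Fix $s\ge6$; the $o(1)$ terms may now depend on $s$ as well as $\delta$. Let $N=n+k$, where $n\ge1$ and $6\xi\le k\le(s+1)\xi$. We apply Proposition \ref{prop:nonlinear} with $T=H_N$ and $L=\xi$, so that
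\[v(y)=h_p(N-y_1)\one\{N-y_1\ge\xi\}.\]
Let $\phi^*=\sup_{j\ge\xi}\phi(j)$. This is finite by \eqref{eq:S}, since $h_p\le S$. We bound the three errors in \eqref{eq:nonlinear} in turn.

If $\dist(K,T)<3\xi$, then $K$ meets $H_{n+k/2}$. By \eqref{eq:back}, \eqref{eq:kappa} and \eqref{eq:weights}, this has probability at most
\[C\xi^{-2}e^{-\kappa k/2}\big(e^{-\kappa n}+\eps\xi^2e^{-mn}\big)\le C\delta^{-2}e^{-\kappa k/4}\,\xi^{-2}e^{-mN}\le C\delta\,\xi^{-2}e^{-mN}.\]
The second error is at most $C\phi^*\hat b(m)\,\xi^{-2}e^{-mN}$.

For the third, and for later use, let
\[Y=\sum_{y\in K\cap H_n}e^{3m(y_1-n)/4}\ \ge\ |K\cap\Lambda| .\]
Summing \eqref{eq:S} over slabs gives $\sum_{y\in H_n}\tau_p(y-w)e^{3m(y_1-n)/4}\le C\xi^2e^{m(w_1-n)}$ for every $w$. By the tree bound and \eqref{eq:weights},
\begin{equation}\label{eq:Y}
\E Y^2\le C\xi^4\sum_w\rho(w)e^{2m(w_1-n)}\le C\xi^6e^{-mn}.
\end{equation}
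So the third error is at most $C\delta^{-4}e^s\xi^{6-d}\cdot\xi^{-2}e^{-mN}$. We conclude that
\begin{equation}\label{eq:fareq}
\big|\phi(N)-\xi^2e^{mN}\,\E[1-e^{-\eps\cM(v)}]\big|\le C\delta+o(1)(1+\phi^*).
\end{equation}

\emph{Step 3: the upper bound.} For this step, fix a small $\delta$, and take $s=6$ and $k=\lceil6\xi\rceil$. Since $v\le C\xi^{-2}$ and $a$ is supported in $H_n$,
\[\E[1-e^{-\eps\cM(v)}]\le\sum_ya(y)v(y)\le C\xi^{-2}e^{-mn}\hat a(m)\le C\xi^{-2}e^{-mN}.\]
By \eqref{eq:fareq}, $\phi(N)\le C+o(1)\phi^*$ for all $N>k$. For $\xi\le N\le k$, \eqref{eq:chs} gives $\phi(N)\le C$. Since $\phi^*<\infty$, it follows that $\phi^*\le C$.

\emph{Step 4: linearization.} Return to general $\delta$ and $s$. By Step 3, $v(y)\le C\xi^{-2}e^{-3m(N-y_1)/4}$, so $\cM(v)\le C\xi^{-2}e^{-3mk/4}Y$. By \eqref{eq:Y},
\[0\le\sum_ya(y)v(y)-\E[1-e^{-\eps\cM(v)}]\le\eps^2\,\E[\cM(v)^2]\le C\delta^{-4}e^{-mk/2}\,\xi^{-2}e^{-mN}.\]
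We combine this with \eqref{eq:fareq}, and discard the terms $y\notin\Sigma$ using Lemma \ref{lem:kernel} and Step 3. For $s\xi\le k\le(s+1)\xi$, we obtain
\begin{equation}\label{eq:average}
\Big|\phi(N)-\sum_{y\in\Sigma}a(y)e^{my_1}\phi(N-y_1)\Big|\le C\delta+C\delta^{-4}e^{-s/2}+o(1).
\end{equation}
The weights $a(y)e^{my_1}$ in this sum have total mass $1+O(\delta)+o(1)$.

Let $k_0=\lceil s\xi\rceil$ and $N>(s+1)\xi$. We use \eqref{eq:average} twice, with $n=N-k$, and recall that $h_p$ is nonincreasing. If $k=k_0$, then $\phi(N-y_1)\ge e^{-\sqrt\delta}\phi(k_0)$ for all $y\in\Sigma$. If $k=k_0+\lceil\sqrt\delta\,\xi\rceil$, then $\phi(N-y_1)\le e^{2\sqrt\delta}\phi(k_0)$ for all $y\in\Sigma$. Hence
\[\sup_{N>(s+1)\xi}|\phi(N)-\phi(k_0)|\le C\sqrt\delta+C\delta^{-4}e^{-s/2}+o(1).\]
Let $p\nearrow p_c$, then $s\to\infty$, then $\delta\searrow0$. Since $\phi(k_0)\ge c$, this proves \eqref{eq:flat}.
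\end{proof}

\subsection{From hyperplanes to boxes}

\begin{lem}\label{lem:faces}
For $p<p_c$ close enough to $p_c$ and $n\ge3\xi$,
\[1-Ce^{-mn/20}\le\frac{\pi_p(n)}{2d\,h_p(n)}\le1 .\]
\end{lem}

\begin{proof}
Let $k=n-\lceil\xi\rceil\ge\xi$. We first show that, for $y\in\partial B(k)$,
\begin{equation}\label{eq:exit}
\prob_p(0\lra y\ins B(k))\le C\xi^{1-d}e^{-0.95m|y|}.
\end{equation}
Choose a half-space $\mathbb H\supseteq B(k)$ with $y\in\partial\mathbb H$. Fix $\delta$ so small that the decay rate in \eqref{eq:hsexp} at parameter $q$ is at least $2m$. We condition on the $q$-open cluster of $y$ in $\mathbb H$, as in the proof of \eqref{eq:back}. This bounds the left side of \eqref{eq:exit} by
\[C\br y^{1-d}e^{-2m|y|}+C\xi^{-2}\sum_z\tau_p(z)\br{y-z}^{1-d}e^{-2m|y-z|}.\]
By \eqref{eq:095}, the sum is at most $Ce^{-0.95m|y|}\sum_z\br z^{2-d}\br{y-z}^{1-d}e^{-m|y-z|}$. In this last sum, the regions $|z|<\xi/2$ and $|z|\ge\xi/2$ each contribute at most $C\xi^{3-d}$. This proves \eqref{eq:exit}.

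The event $\{0\lra\partial B(n)\}$ is a union of $2d$ events of probability $h_p(n)\ge c\,\xi^{-2}e^{-mn}$. Let $\ve\ne\ve'$ belong to $\{\pm\ve_1,\dots,\pm\ve_d\}$, and put $T=\{x:x\cdot\ve\ge n\}$ and $T'=\{x:x\cdot\ve'\ge n\}$. By inclusion--exclusion, it suffices to prove
\begin{equation}\label{eq:two}
\prob_p(0\lra T,\ 0\lra T')\le C\xi^{-2}e^{-1.05mn}.
\end{equation}
On this event, some vertex $w$ is joined to $0$, $T$ and $T'$ by edge-disjoint open paths.

\emph{Case 1: $w\in B(k)$.} Let $t=w\cdot(\ve+\ve')$. Then $t\le\sqrt2|w|$ and $t\le2n$, so
\[0.95|w|+2n-t\ge0.95\sqrt2\,n\ge1.3n .\]
By BK, \eqref{eq:095} and Proposition \ref{prop:far}, this case has probability at most
\[\sum_{w\in B(k)}\tau_p(w)\,h_p(n-w\cdot\ve)\,h_p(n-w\cdot\ve')\le C\xi^{-4}n^2e^{-1.3mn}.\]

\emph{Case 2: $w\notin B(k)$.} Let $y$ be the first vertex of $\partial B(k)$ on the path from $0$ to $w$. Put $j=\min\{y\cdot\ve,y\cdot\ve'\}\le k$. Then $0\lra y$ in $B(k)$, and disjointly $y$ is connected to the farther of $T$ and $T'$. The latter event has probability $h_p(n-j)\le C\xi^{-2}e^{-m(k-j)}$.

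If $j>k/2$, then two coordinates of $y$ exceed $k/2$ in absolute value, so $|y|\ge\sqrt5\,k/2$. If $j\le k/2$, then $k-j\ge k/2$ and $|y|\ge k$. Either way, $0.95|y|+k-j\ge1.06k$. By BK and \eqref{eq:exit}, this case has probability at most $C\xi^{-2}(k/\xi)^{d-1}e^{-1.06mk}$.

The two cases together give \eqref{eq:two}.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:const}}\label{sec:proofs}

\subsection{The scaling function}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Continuity and monotonicity of $f$ follow from Lemma \ref{lem:pde}. For $s\ge3$, take $n=\lceil s\xi\rceil$ in Lemma \ref{lem:faces} and let $p\nearrow p_c$. By Corollary \ref{cor:window},
\[U_s(0)=2d\,W_s(0)\big(1+O(e^{-s/20})\big).\]
Since $W_s(0)\sim6s^2e^{-s}$, this proves \eqref{eq:ftail}. Corollary \ref{cor:window} at $p=p_c$ also gives
\begin{equation}\label{eq:hcrit}
k^2h_{p_c}(k)\sim6\cA(k)\qquad\text{as }k\to\infty .
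\end{equation}

To prove uniformity in $n$, it suffices to check \eqref{eq:main1} and \eqref{eq:main2} along every sequence of pairs $(n,p)$ with $p\to p_c$ from below. After passing to a subsequence, we are in one of three cases.

\emph{Case 1: $n$ is constant.} Then eventually $k=n$. The claims follow from the continuity of $\pi_p(n)$ and the left-continuity of $h_p(n)$ in $p$, since $f(0)=f_H(0)=1$.

\emph{Case 2: $n\to\infty$ and $n/\xi\to s<\infty$.} Then $k/n\to1/\max\{1,s\}$. The claims follow from Corollary \ref{cor:window}, \eqref{eq:hcrit}, and the continuity of $f$ and $f_H$.

\emph{Case 3: $n/\xi\to\infty$.} Then eventually $k=\lceil\xi\rceil$. For each fixed $s>0$, Corollary \ref{cor:window} gives
\[\phi(\lceil s\xi\rceil)/\cA(k)\to s^{-2}e^sW_s(0).\]
The right side tends to $6$ as $s\to\infty$. By \eqref{eq:flat}, it follows that $\phi(n)/\cA(k)\to6$. Together with Lemma \ref{lem:faces}, this yields
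\[h_p(n)\sim6\cA(k)\,\xi^{-2}e^{-n/\xi},\qquad\pi_p(n)\sim12d\,\cA(k)\,\xi^{-2}e^{-n/\xi}.\]
The first relation is \eqref{eq:main2}, by \eqref{eq:hcrit} and $f_H(s)\sim s^2e^{-s}$. The second is \eqref{eq:main1}, by \eqref{eq:ftail}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The limit of $k^2\pi_{p_c}(k)$ is positive by \eqref{eq:chs}. By \eqref{eq:hcrit}, $k^2h_{p_c}(k)$ also has a positive limit. In Theorem \ref{thm:main}, either $k=n$ or $n>k\ge\xi(p)$. So $k$ may be replaced by $n$ at the cost of a uniform factor $1+o(1)$.
\end{proof}

\subsection{Bounds in the whole subcritical phase}

\begin{proof}[Proof of Theorem \ref{thm:const}]
Fix $p_0\in[p_c/2,p_c)$ such that the bounds of Proposition \ref{prop:far} hold on $[p_0,p_c)$. For $p\in[p_0,p_c]$, the theorem follows from \eqref{eq:chs} when $n\le\xi(p)$, and from Proposition \ref{prop:far} when $n\ge\xi(p)$.

It remains to show that $h_p(n)\asymp e^{-mn}$ uniformly in $p\le p_0$ and $n\ge1$. In this range $\chi=\chi(p)\le C$ and $m=m(p)\ge c$.

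\emph{Upper bound.} Let $h^+(k)=\prob_p(0\lra H_k\ins H_0)$. Cut a self-avoiding open path from $0$ to $H_k$ at a vertex $z$ with minimal first coordinate. By BK,
\[h_p(k)\le\sum_{z:\,z_1\le0}\tau_p(z)\,h^+(k-z_1)\le\chi\,h^+(k).\]
The event $\{0\lra H_n\}$ is determined by the edges not contained in $H_n$. On this event, choose a vertex of $\partial H_n$ joined to $0$ by such edges, and continue from it inside $H_n$. By independence,
\[h_p(n+k)\ge h_p(n)\,h^+(k)\ge h_p(n)\,h_p(k)/\chi .\]
Thus $h_p/\chi$ is supermultiplicative, and so $h_p(n)\le\chi e^{-mn}$.

\emph{Lower bound.} By \eqref{eq:basic}, $S(i)\le Ci^{d-1}e^{-mi}$ for $i\ge1$, so $\sum_{i\ge1}e^{mi}S(i)^2\le C$. Suppose that $0<\mu\le m$ and $S(j)\le Me^{-\mu j}$ for all $j\in\Z$. Then the denominator in \eqref{eq:second} is at most
\begin{equation}\label{eq:denom}
\chi^2S(n)+\sum_{i\ge1}S(n-i)S(i)^2\le CMe^{-\mu n}.
\end{equation}

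For $0<\mu<m$, let $M=\max_jS(j)e^{\mu j}$, attained at $N$. If $N\le0$, then $M\le\chi$. Otherwise, the upper bound just proved, \eqref{eq:second} and \eqref{eq:denom} give
\[\chi e^{-\mu N}\ge h_p(N)\ge cMe^{-\mu N}.\]
In both cases $M\le C$. Letting $\mu\nearrow m$, we see that \eqref{eq:denom} holds with $\mu=m$ and $M=C$. Since $S(n)\ge e^{-mn}$ by \eqref{eq:basic}, the inequality \eqref{eq:second} gives $h_p(n)\ge c\,e^{-mn}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN84} M.~Aizenman and C.~M. Newman, \emph{Tree graph inequalities and critical behavior in percolation models}, J. Stat. Phys. \textbf{36} (1984), 107--143.

\bibitem{ASS} A.~Asselah, B.~Schapira, and P.~Sousi, \emph{Capacity in high dimensional percolation}, arXiv:2509.21253.

\bibitem{BS} G.~Barles and P.~E. Souganidis, \emph{Convergence of approximation schemes for fully nonlinear second order equations}, Asymptotic Anal. \textbf{4} (1991), 271--283.

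\bibitem{BA91} D.~J. Barsky and M.~Aizenman, \emph{Percolation critical exponents under the triangle condition}, Ann. Probab. \textbf{19} (1991), 1520--1536.

\bibitem{BH} A.~Blanc-Renaudie and T.~Hutchcroft, \emph{Super-Brownian limits and the $k$-point function for high-dimensional percolation}, arXiv:2607.22387.

\bibitem{BN} A.~Blanc-Renaudie and A.~Nachmias, \emph{Critical percolation on the discrete torus in high dimensions}, arXiv:2512.19672.

\bibitem{CCFK} M.~Cabezas, D.~Croydon, A.~Fribergh, and N.~Kawamoto, \emph{Range convergence and sharp one-arm asymptotics for the critical percolation cluster in high dimensions}, arXiv:2607.24561.

\bibitem{CCC} M.~Campanino, J.~T. Chayes, and L.~Chayes, \emph{Gaussian fluctuations of connectivities in the subcritical regime of percolation}, Probab. Theory Related Fields \textbf{88} (1991), 269--341.

\bibitem{CI} M.~Campanino and D.~Ioffe, \emph{Ornstein--Zernike theory for the Bernoulli bond percolation on $\Zd$}, Ann. Probab. \textbf{30} (2002), 652--682.

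\bibitem{CCHS} S.~Chatterjee, P.~Chinmay, J.~Hanson, and P.~Sosoe, \emph{Robust construction of the incipient infinite cluster in high dimensional critical percolation}, arXiv:2502.10882.

\bibitem{CHS} S.~Chatterjee, J.~Hanson, and P.~Sosoe, \emph{Subcritical connectivity and some exact tail exponents in high dimensional percolation}, arXiv:2107.14347.

\bibitem{DM} L.~D'Alimonte and I.~Manolescu, \emph{Near-critical Ornstein--Zernike theory for the planar random-cluster model}, preprint.

\bibitem{DMPS} H.~Duminil-Copin, A.~Markar, R.~Panis, and G.~Slade, \emph{A random walk approach to high-dimensional critical phenomena}, arXiv:2605.21438.

\bibitem{D91} E.~B. Dynkin, \emph{A probabilistic approach to one class of nonlinear differential equations}, Probab. Theory Related Fields \textbf{89} (1991), 89--115.

\bibitem{EGPS} D.~van Engelenburg, C.~Garban, R.~Panis, and F.~Severo, \emph{One-arm exponents of high-dimensional percolation revisited}, arXiv:2510.21595.

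\bibitem{FH17} R.~Fitzner and R.~van der Hofstad, \emph{Mean-field behavior for nearest-neighbor percolation in $d>10$}, Electron. J. Probab. \textbf{22} (2017), no.~43.

\bibitem{GPS} C.~Garban, G.~Pete, and O.~Schramm, \emph{The scaling limits of near-critical and dynamical percolation}, J. Eur. Math. Soc. \textbf{20} (2018), 1195--1268.

\bibitem{G99} G.~Grimmett, \emph{Percolation}, 2nd ed., Springer, 1999.

\bibitem{H90} T.~Hara, \emph{Mean-field critical behaviour for correlation length for percolation in high dimensions}, Probab. Theory Related Fields \textbf{86} (1990), 337--385.

\bibitem{H08} T.~Hara, \emph{Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals}, Ann. Probab. \textbf{36} (2008), 530--593.

\bibitem{HMS} T.~Hutchcroft, E.~Michta, and G.~Slade, \emph{High-dimensional near-critical percolation and the torus plateau}, Ann. Probab. \textbf{51} (2023), 580--625.

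\bibitem{K87} H.~Kesten, \emph{Scaling relations for 2D-percolation}, Comm. Math. Phys. \textbf{109} (1987), 109--156.

\bibitem{KN11} G.~Kozma and A.~Nachmias, \emph{Arm exponents in high dimensional percolation}, J. Amer. Math. Soc. \textbf{24} (2011), 375--409.

\bibitem{LG99} J.-F. Le~Gall, \emph{Spatial branching processes, random snakes and partial differential equations}, Birkh\"auser, 1999.

\bibitem{LS} Y.~Liu and G.~Slade, \emph{Crossover from subcritical to critical decay: random walk, self-avoiding walk, percolation}, arXiv:2605.15545.

\bibitem{N80} C.~M. Newman, \emph{Normal fluctuations and the FKG inequalities}, Comm. Math. Phys. \textbf{74} (1980), 119--128.

\bibitem{PS} R.~Panis and B.~Schapira, \emph{On reversing the Simon--Lieb inequality in high-dimensional percolation}, arXiv:2605.30299.

\end{thebibliography}

\end{document}
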